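\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm i}\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}\newcommand{\jj}{\mathbf j}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\br}[1]{\langle#1\rangle}
\allowdisplaybreaks
\title{Effective stability beyond Bourgain's time scale\\
for nonlinear Schr\"odinger equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

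\begin{abstract}
We consider the nonlinear Schr\"odinger equation on the circle with a random
convolution potential and an analytic nonlinearity whose cubic term does not
vanish. For almost every potential and every analytic initial datum of small
size $\eps$, we prove that the actions and any prescribed Sobolev norm are
almost conserved up to the time $\exp(cL^4/(\log L)^2)$, where
$L=\log(1/\eps)$. The exponent is the square of the exponent $L^2/\log L$,
which goes back to Bourgain and has been expected to be optimal. We also exceed
Bourgain's scale for Gevrey data of every exponent $\theta>1/2$. On these
times no choice of the potential avoids resonances. We show that the relevant
resonances span a module of small rank, simultaneously for all initial data,
and we confine the resulting motion by the convexity of the Birkhoff normal
form.
\end{abstract}
\tableofcontents

\section{Introduction}
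\subsection{Effective stability and Bourgain's time scale}
For how long do the actions of a Hamiltonian PDE stay near their initial
values? In finite dimension the corresponding question is answered by
Nekhoroshev's theorem \cite{N77,L92}. Its proof has an analytic part, which
removes nonresonant harmonics, and a geometric part, which uses steepness or
convexity to confine the motion caused by the resonant ones.

Most results for PDEs use only the analytic part. One introduces a parameter,
typically a convolution potential, and chooses it so that no resonance occurs
up to a high order. This gives polynomial times for smooth data \cite{BG06} and
superpolynomial times for analytic or Gevrey data \cite{FG13,BMP20}. For data
of size $\eps$ the benchmark is
\begin{equation}\label{eq:B}
 \exp\Bigl(c\,\frac{L^2}{\log L}\Bigr),\qquad L=\log(1/\eps).
\end{equation}
This time occurs for lattices in \cite{BFG88} and for PDEs in Bourgain's paper
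\cite[equation (2.14)]{B04}. It is quoted in \cite{BG25,BCGW24} as the time
that Bourgain suggested to be optimal in the analytic setting. Bernier and
Gr\'ebert \cite{BG25} reach it for NLS with multipliers that are constant on
dyadic blocks. Bernier, Camps, Gr\'ebert and Wang \cite{BCGW24} reach it for
most Gevrey data of the Schr\"odinger--Poisson equation. Yu and Li
\cite{YL26}, whose paper is our starting point, prove it for all small Gevrey
data in a class of equations that includes NLS with almost every even
potential. They also construct a nonlocal Hamiltonian in that class for which
the Gevrey norm is amplified by a fixed factor on the same scale.

These results do not decide whether the actions of NLS itself can move at the
time \eqref{eq:B}. To go much further one needs the geometric part of
Nekhoroshev's argument. It has been carried out for PDEs when the data are
entire or concentrated on finitely many modes \cite{Bam99,P99,BGe24}. Its
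exponents degenerate with the number of modes, however, and the fast diffusion
found by Bourgain and Kaloshin in high dimension \cite{BK05} has been a reason
to doubt its use in general; see \cite[Section 1.2]{BCGW24}. We show that for
NLS with a random potential it applies to all small analytic data, and that it
squares the exponent in \eqref{eq:B}.

\subsection{Main result}
Consider on $\mathbb T=\RR/2\pi\ZZ$ the equation
\begin{equation}\label{eq:NLS}
 \ii\partial_tu=-\partial_x^2u+V*u+f(|u|^2)u,\qquad (V*u)_j=V_ju_j,
\end{equation}
where $u_j$ are the Fourier coefficients of $u$. The function $f$ is real
analytic near zero, with $f(0)=0$ and $f'(0)\ne0$. Put $\br j=\max(1,|j|)$.
Fix $\gamma\ge0$ and positive numbers $\tau_j\asymp\br j^{-\gamma}$, and let
\begin{equation}\label{eq:law}
 V_j=\tau_jv_j,\qquad (v_j)_{j\in\ZZ}\ \text{independent and uniform in }[-1,1].
\end{equation}
This includes the laws used in \cite{B05,FG13,BMP20}. Define
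\begin{equation}\label{eq:scales}
 \Phi_1(L)=\frac{L^4}{(\log L)^2},\qquad
 \Phi_\theta(L)=\Bigl(\frac L{\log L}\Bigr)^{\max\{1+2\theta,\;2\theta(1+\theta)\}}
 \quad(\tfrac12<\theta<1).
\end{equation}

\begin{theorem}[Stability beyond Bourgain's scale]\label{thm:main}
Fix $\frac12<\theta\le1$, $s>0$ and $\sigma\ge1$. There is $c>0$ such that,
for almost every $V$, the following holds with some $\eps_0(V)>0$. If
$0<\eps<\eps_0(V)$ and
\begin{equation}\label{eq:data}
 |u_j(0)|\le\eps\,\ee^{-s|j|^\theta}\qquad(j\in\ZZ),
\end{equation}
then the solution of \eqref{eq:NLS} exists in $H^\sigma(\mathbb T)$ for
$|t|\le\exp(c\,\Phi_\theta(L))$, $L=\log(1/\eps)$, and on this interval
\begin{equation}\label{eq:conclusion}
 \sum_{j\in\ZZ}\br j^{2\sigma}\,\bigl||u_j(t)|^2-|u_j(0)|^2\bigr|\le\eps^3 .
\end{equation}
One can choose $\eps_0$ so that $\mathbb P(\eps_0(V)<x)\le Cx^{1/200}$.
\end{theorem}

The initial datum is subject to no nonresonance or genericity condition. For
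every $\theta>1/2$ the quotient of $\Phi_\theta(L)$ by $L^2/\log L$ exceeds a
positive power of $L$. Thus \eqref{eq:B} is not the optimal time for
\eqref{eq:NLS} when stability means almost conservation of the actions, as in
Nekhoroshev's theorem, or control of Sobolev norms. The theorem does not bound
the Gevrey norm itself, so it is consistent with the examples of \cite{YL26}.

\subsection{Contributions and the main steps of the proof}
We describe the analytic case $\theta=1$. The monomials that can have size at
least $\ee^{-x}$ on the data \eqref{eq:data} carry about $\ee^{C\sqrt x}$
different small divisors. For a typical potential, a Birkhoff normal form
therefore reduces the nonintegrable terms to size $\ee^{-cL^2}$.

At that size resonances appear for every potential. Let
$m=\lceil10L\rceil$. By the pigeonhole principle, two distinct subsets of
$\{1,\dots,m\}$ have the same cardinality, the same sum, and frequency sums
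that differ by at most $Cm^62^{-m}\le\eps^6$. This divisor is much smaller than
the nonlinear frequency scale $\eps^2$, and its monomial can have size
$\ee^{-CL^2}$.

A convexity argument controls a perturbation of size $\ee^{-cL^2}$ if there
are at most $cL^2/\log L$ degrees of freedom. Over a time $\ee^\Phi$ about
$\Phi$ modes are relevant, so a direct application gains nothing. The main new
point is that the number of modes can be replaced by the rank of the resonance
module, and that \emph{this rank is $O(\sqrt\Phi)$ for all initial data at
once}. At precision $\ee^{-\eta}$ the initial actions take $\ee^{C\eta^2}$
values. At each value, $n$ prescribed independent resonances hold with
probability about $\ee^{-n\eta}$, and they can be prescribed in
$\ee^{Cn\sqrt\Phi}$ ways. A union bound excludes them all when $\eta$ is a
large multiple of $\sqrt\Phi$ and $n$ is a large multiple of $\eta$. The choice
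$n\asymp L^2/\log L$ gives $\Phi_1$.

Two further difficulties come from the infinite dimension. First, a resonance
can excite a mode that was initially negligible, and this mode can then enter
new resonances. We therefore prove the rank bound while constructing a set of
active modes, which may contain exponentially large indices. Second, the convex
part of the Hamiltonian is quartic in the amplitudes of weakly excited modes,
so it cannot dominate terms that are cubic in them. The arithmetic of the
dispersion $j^2$ shows that the resonant terms of this kind are negligible.

Several ingredients are known. Following a Birkhoff normal form by a
Nekhoroshev estimate is the idea of Morbidelli and Giorgilli \cite{MG95}. The
confinement by Dirichlet approximation and periodic averaging is Lochak's
\cite{L92}. The iteration is Neishtadt's \cite{Ne84}, in Cartesian variables as
in \cite{FGB98,P99}. Smooth cutoffs of the divisors are used in \cite{DH15}.
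Our expansion of the high frequencies is related to the T\"oplitz--Lipschitz
property of \cite{EK10}, and we separate the very high modes as in
\cite{BCGW24}. We prove the versions that we need.

\subsection{Organization of the paper}
Section~\ref{sec:setting} fixes the notation and the parameters.
Section~\ref{sec:nf} gives the first normal form, and Section~\ref{sec:rank}
proves the rank bound. Section~\ref{sec:iteration} contains an averaging lemma,
which is applied twice in Section~\ref{sec:second} to produce two almost
conserved quantities. Section~\ref{sec:stability} proves
Theorem~\ref{thm:main}, and Section~\ref{sec:comparison} compares it with
earlier results. The appendix proves three technical lemmas.

\section{Setting}\label{sec:setting}
Constants $C$ depend only on $f,(\tau_j),\gamma,\theta,s,\sigma$. We first
choose $0<\nu\le1/100$ small in terms of these data. We then take an integer
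$L$, large in terms of $\nu$, and put $\eps=\ee^{-L}$.

\subsection{Parameters and two arithmetic lemmas}
Let $\ell=\log L$. Put $K=L^2$ if $\theta=1$ and $K=L^2/\ell$ otherwise, and set
\begin{gather*}
 \kappa=\nu K,\qquad n=\lfloor\nu\kappa/\ell\rfloor,\qquad
 \eta=\nu n^\theta,\qquad \Phi=\nu\eta\max\{\eta^\theta,L/\ell\},\\
 \delta=\ee^{-\kappa},\qquad T=\ee^\Phi,\qquad \zeta=T^{-2},\qquad
 r=L^5,\qquad N=\lfloor1/(3\delta)\rfloor .
\end{gather*}
Here $\delta$ is the resonance threshold, $n$ the bound on the rank, $T$ the
stability time, and $\zeta$ the size allowed for inactive modes. We have
$\Phi\asymp_\nu\Phi_\theta(L)$ and
\begin{equation}\label{eq:relations}
 L\ll\kappa\ll\Phi\le L^4,\quad L^n\le\delta^{-\nu},\quad
 \ell\ll\eta\le\kappa/2,\quad \kappa\ll n\eta,\quad \Phi\ell/\kappa\le\nu\eta,
\end{equation}
where $x\ll y$ means $x/y\to0$ as $L\to\infty$. The relation $\kappa\ll\Phi$
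uses $\theta>1/2$. We write
\[
 x\lesssim y\quad\text{if}\quad x\le\delta^{-C}y .
\]
For large $L$, any fixed power of $1/\delta$ is smaller than $T^{1/4}$, and
$\ee^{-r}\le\zeta^3$.

Let $c_0=\min\{1/20,s/8\}$. For a finitely supported $k\in\ZZ^\ZZ$ define
\begin{gather*}
 |k|_1=\sum|k_j|,\qquad p_1(k)=\sum k_jj,\qquad p_2(k)=\sum k_jj^2,\qquad
 |k|_*=\sum|k_j|(L+|j|^\theta),\\
 |k|_\mu=\sum|k_j|\mu_j,\qquad \mu_j=\min\{c_0(L+|j|^\theta),\kappa\}.
\end{gather*}
The weight $\mu_j$ is truncated because a resonance may raise a high mode to
the size of a power of $\delta$. The unit vectors are denoted by $e_j$.

\begin{lemma}[Counting]\label{lem:count}
For $L\le x\le L^5$, the number of vectors with $|k|_*\le x$ is at most
$\exp(C\min\{x\ell/L,\,x^{1/(1+\theta)}\})$. In particular it is at most
$\ee^{C\sqrt\nu L}$ for $x=100\kappa/c_0$, and at most $\ee^{C\sqrt\nu\eta}$
for $x=6\Phi/c_0$.
\end{lemma}

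\begin{lemma}[Three-wave interactions]\label{lem:three}
If $|k|_1\le3$, then $|j|\le2(p_1(k)^2+|p_2(k)|)$ for every $j\in\supp k$.
\end{lemma}
Both proofs are in Appendix~\ref{app}.

\subsection{Hamiltonian conventions}
Until Subsection~\ref{sub:end} we work with the Galerkin system on the modes
$|j|\le N_\infty=\lceil\ee^{2T}\rceil$, so all flows are finite dimensional.
Put $\omega_j=j^2+V_j$, $I_j=u_j\bar u_j$ and $M=\sum I_j$. On complex domains
$u_j$ and $\bar u_j$ are independent variables. A point is real if they are
conjugate, and a function is real if it is real at real points.

For $\jj\in\ZZ^{2m}$ let $\iota_i=1$ for $i\le m$ and $\iota_i=-1$ for $i>m$.
Write
\[
 u^\jj=u_{j_1}\cdots u_{j_m}\bar u_{j_{m+1}}\cdots\bar u_{j_{2m}},\qquad
 k(\jj)=\sum_i\iota_ie_{j_i},\qquad \mathcal I_m=\{\jj:p_1(k(\jj))=0\}.
\]
Let $\sum_{m\ge2}a_mx^m$ be the primitive of $f$, so that $|a_m|\le C^m$ and
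$a_2\ne0$. The equation is $\dot u=X_H(u)$, where
$(X_F)_j=-\ii\partial_{\bar u_j}F$ and
\[
 H=H_0+P,\qquad H_0=\omega\cdot I,\qquad
 P=\sum_{m\ge2}a_m\sum_{\jj\in\mathcal I_m}u^\jj .
\]
The derivative of $F$ along $X_G$ is
$\{F,G\}=-\ii\sum_j(\partial_{u_j}F\,\partial_{\bar u_j}G-
\partial_{\bar u_j}F\,\partial_{u_j}G)$.

The rotation $\mathsf R_\varphi$ multiplies $u_j$ by $\ee^{\ii\varphi_j}$ and
$\bar u_j$ by $\ee^{-\ii\varphi_j}$. The Fourier components of $F$ are defined
by $F\circ\mathsf R_\varphi=\sum_k\ee^{\ii k\cdot\varphi}F_k$. For any vector
$\lambda$ they satisfy
\begin{equation}\label{eq:eigen}
 \{\lambda\cdot I,F_k\}=\ii(k\cdot\lambda)F_k .
\end{equation}
Space translations are the rotations with $\varphi_j=ja$. If $F$ is translation
invariant, then $F_k=0$ unless $p_1(k)=0$.

We use the norms $\|u\|_\sigma^2=\sum\br j^{2\sigma}|u_j|^2$ and
$\|u\|_G=\sum\ee^{s|j|^\theta/2}|u_j|$. At complex points we take the larger of
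the norms of $u$ and $\bar u$. Both norms depend only on the moduli $|u_j|$ and
are algebra norms for convolution. Hence, in either norm,
\begin{equation}\label{eq:field}
 \|X_F(u)\|\le C^m\sup_\jj|F_\jj|\,\|u\|^{2m-1}
 \qquad\text{for }F=\sum_{\jj\in\mathcal I_m}F_\jj u^\jj .
\end{equation}
If every term of the vector field has two inputs above some cutoff, two of the
factors $\|u\|$ may be replaced by the norm of that part of $u$.

\section{Resonance and normal form}\label{sec:nf}
\subsection{The first normal form}
Fix a smooth even function $0\le\chi\le1$, equal to one on
$[-\frac12,\frac12]$ and supported in $[-1,1]$. For $\alpha>0$ put
$\chi_\alpha(x)=\chi(x/\alpha)$ and $\psi_\alpha(x)=(1-\chi_\alpha(x))/x$. In
this section $\alpha=\eps^{1/100}$.

\begin{proposition}[First normal form]\label{prop:nf}
For every potential there is a real canonical map $\Psi_1$ with
$M\circ\Psi_1=M$ such that, in either norm,
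\begin{equation}\label{eq:nearid}
 \|\Psi_1^{\pm1}(u)-u\|\le C\eps^{-1/20}\|u\|^3\qquad(\|u\|\le\eps^{1/2}),
\end{equation}
and
\[
 H\circ\Psi_1=H_0+2a_2M^2+Z(I)+R+E_1 .
\]
The terms have the following properties.
\begin{enumerate}
\item $Z$ and $R$ are real combinations of monomials $u^\jj$,
$\jj\in\mathcal I_m$, $2\le m\le r$, with coefficients bounded by
$\eps^{-(m-1)/20}$. The quartic coefficients are bounded by $|a_2|$.
\item Every monomial of $R$ has $k(\jj)\ne0$ and
$|k(\jj)\cdot\omega|\le\eps^{1/100}$.
\item $Z=-a_2\sum I_j^2+Z_*$, where $|\partial_j\partial_lZ_*(I)|\le\eps^{1/2}$
for complex $I$ with $\|I\|_{\ell^1}\le\eps$.
\item $\|X_{E_1}(u)\|_\sigma\le\ee^{-r}$ for $\|u\|_\sigma\le\eps^{3/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The generator.}
We take for $\Psi_1$ the time-one map of $G=\sum_{m=2}^rG_m$, where $G_m$ has
degree $2m$. With $\ad=\{\cdot,G\}$, the Taylor series of $H\circ\Psi_1$ is
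$H_0+\{H_0,G\}+B$, where
\[
 B=P+\sum_{l\ge1}\ad^l\Bigl(\frac P{l!}+\frac{\{H_0,G\}}{(l+1)!}\Bigr).
\]
The part $B_m$ of degree $2m$ involves only $G_{m'}$ with $m'<m$. We define
$G_m$ and $Y_m$ by multiplying the coefficient of $u^\jj$ in $B_m$ by
$\ii\psi_\alpha(k(\jj)\cdot\omega)$ and by $\chi_\alpha(k(\jj)\cdot\omega)$,
respectively. Both are real, and $\{H_0,G_m\}=Y_m-B_m$ by \eqref{eq:eigen}.
Thus $E_1=H\circ\Psi_1-H_0-\sum_{m\le r}Y_m$ vanishes to order $2r+2$.

\emph{Structure of the coefficients.}
Call a partition $\pi$ of $\{1,\dots,2m\}$ admissible if every block $S$ has
$\iota_S:=\sum_{i\in S}\iota_i=\pm1$. Put
\[
 j_S=\iota_S\sum_{i\in S}\iota_ij_i,\qquad
 \Omega_\pi(\jj)=\sum_{S\in\pi}\iota_S\,\omega_{j_S}.
\]
An \emph{elementary factor} is $\chi_\alpha$, $\chi_\alpha-1$ or $\psi_\alpha$
evaluated at some $\Omega_\pi(\jj)$. We claim that the coefficient of $u^\jj$
in $B_m$ can be written as a linear combination of products of at most $2m-4$
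elementary factors. The combination is independent of $\jj$ and $v$, and the
sum $\beta_m$ of the moduli of its weights is at most $(Cr^2)^{m-1}$. The
Galerkin cutoff deletes some products, independently of $v$. It deletes none
when all $|j_i|\le N$.

A bracket of total degree at most $2r$ is a sum of at most $2r^2$ contractions.
In a contraction, momentum conservation replaces the contracted index of one
monomial by $j_S$, where $S$ consists of the remaining factors of the other
monomial. Admissible partitions therefore give admissible partitions. A term of
$B_m$ with $l\ge1$ brackets comes from degrees $2m_0,\dots,2m_l$ with
$\sum(m_i-1)=m-1$. By induction it has at most $\sum(2m_i-3)\le2m-4$ elementary
factors, and
\[
 \beta_m\le|a_m|+\sum_{l\ge1}(2r^2)^l\sum_{\sum(m_i-1)=m-1}
 (|a_{m_0}|+\beta_{m_0})\beta_{m_1}\cdots\beta_{m_l}.
\]
Choose $x=1/(Cr^2)$ so that $\mathsf a=\sum|a_m|x^{m-1}\le1/(40r^2)$. If
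$\sum_{m'<m}\beta_{m'}x^{m'-1}\le2\mathsf a$, the recurrence gives
$\sum_{m'\le m}\beta_{m'}x^{m'-1}\le\mathsf a+3\mathsf a\sum_{l\ge1}10^{-l}
\le2\mathsf a$. This proves the claim.

Let $\mathfrak A$ be the Banach algebra of Lipschitz functions of
$v\in[-1,1]^\ZZ$ for the supremum distance. Its norm is the supremum plus the
Lipschitz constant. An elementary factor has norm at most $Cr\alpha^{-2}$.
The coefficients of $G_m$, $Y_m$ and $\{H_0,G_m\}$ thus have norm at most
\begin{equation}\label{eq:coef}
 (Cr^2)^{m-1}(Cr\alpha^{-2})^{2m-3}\le\eps^{-(m-1)/20}.
\end{equation}

\emph{The flow and the remainder.}
By \eqref{eq:field}, $\|X_G(u)\|\le C\eps^{-1/20}\|u\|^3$ for complex
$\|u\|\le4\eps^{1/2}$. This gives \eqref{eq:nearid}. By Cauchy's estimate, the
differential of the flow $\phi_G^t$, $|t|\le1$, is within $1/2$ of the identity
on the ball of radius $\eps^{1/2}$. We have
\[
 E_1=P\circ\phi_G^1+\int_0^1\{H_0,G\}\circ\phi_G^t\,dt-\sum_{m\le r}Y_m,
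 \qquad X_{F\circ\phi}=(D\phi)^{-1}X_F\circ\phi .
\]
Hence $\|X_{E_1}\|_\sigma\le1$ on that ball. The Schwarz lemma gives the bound
$\eps^{(2r+1)/4}\le\ee^{-r}$ on the ball of radius $\eps^{3/4}$.

\emph{The integrable part.}
Let $R$ collect the monomials of $\sum Y_m$ with $k(\jj)\ne0$. The other
quartic monomials add up to $a_2(2M^2-\sum I_j^2)$, and those of higher degree
define $Z_*$. Write $Z_*$ as a sum over ordered products
$I_{j_1}\cdots I_{j_m}$. Each coefficient is a sum of at most $m!\le r^{m-1}$
coefficients of $Y_m$, so its norm is at most $\eps^{-(m-1)/10}$. Property 3
follows from $\sum_{m\ge3}m^2\eps^{-(m-1)/10}\eps^{m-2}\le\eps^{1/2}$.
\end{proof}

\subsection{The frequency map}
The truncated initial actions will belong to
\[
 \Xi=\{\xi:\ 0\le\xi_j\le\eps^{7/4}\ee^{-s|j|^\theta},\ \
 \xi_j=0\text{ for }|j|>L^{10}\}.
\]
For $\xi\in\Xi$ put $\varpi(\xi)=\omega+\nabla Z(\xi)$. When $\gamma>0$, the
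shift of a high frequency may exceed its random part $V_j$. The next lemma
shows that the excess depends on only a bounded number of parameters.

\begin{lemma}[Expansion of the frequencies]\label{lem:freq}
Let $\bar\gamma=\lceil\gamma\rceil+2$. There are real functions $q_l(\xi,v)$
and $h_j(\xi,v)$, bounded by $\eps$, such that for $|j|\le N$
\begin{equation}\label{eq:freq}
 \varpi_j(\xi)=j^2+\sum_{0\le l<\bar\gamma}q_l\,j^{-l}
 +\tau_j\bigl(v_j+\br j^{-2}h_j\bigr),
\end{equation}
where the sum is omitted for $j=0$, and
\begin{equation}\label{eq:hlip}
 |h_j(\xi,v)-h_j(\xi',v')|\le\eps\|v-v'\|_{\ell^\infty}
 +\eps^{-1}\|\xi-\xi'\|_{\ell^1}.
\end{equation}
\end{lemma}

\begin{proof}
Consider first the indices $L^{40}\le|J|\le N$. Let $\mathfrak B$ be the space
of sequences of the form $F^0(1/J)+|J|^{-\gamma-2}F^1_J$. Here $F^0$ is a
bounded holomorphic $\mathfrak A$-valued function on the disc of radius
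$2L^{-40}$, and $(F^1_J)$ is bounded in $\mathfrak A$. The infimum of
$\sup\|F^0\|+\sup\|F^1\|$ over such representations is a submultiplicative norm.

The monomials that contribute to $\partial_JZ(\xi)$ have one factor $u_J$, one
factor $\bar u_J$, and all other indices bounded by $L^{10}$. Fix these other
indices and an admissible partition $\pi$. If the two large factors lie in one
block, $\Omega_\pi$ does not depend on $J$. Otherwise their blocks have signs
$\iota,\iota'$ and indices $\iota(J+t)$, $\iota'(t'-J)$, with
$|t|,|t'|\le2L^{15}$. If $\iota'=-\iota$ and $t'=-t$, the two frequencies
cancel and $\Omega_\pi$ is again independent of $J$. In all other cases
\[
 \Omega_\pi=\mathsf aJ^2+\mathsf bJ+\mathsf c+\mathsf d_J,\qquad
 \|\mathsf c\|_{\mathfrak A}\le CL^{30},\quad
 \|\mathsf d_J\|_{\mathfrak A}\le C|J|^{-\gamma},
\]
where $\mathsf a\in\{0,\pm2\}$ and $|\mathsf b|\le8L^{15}$ are integers, not
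both zero, and $\mathsf c$ does not depend on $J$. Then
$\chi_\alpha(\Omega_\pi)=0$ and $\psi_\alpha(\Omega_\pi)=1/\Omega_\pi$. By a
Neumann series, $1/(\mathsf aJ^2+\mathsf bJ+\mathsf c)$ is holomorphic in $1/J$
on the disc and has norm at most $2/|J|$. It therefore differs from
$1/\Omega_\pi$ by $O(|J|^{-\gamma-2})$ in $\mathfrak A$.

Every elementary factor thus has norm at most $Cr\alpha^{-2}$ in
$\mathfrak B$, and \eqref{eq:coef} holds in that norm. For each coefficient,
expand $F^0$ to order $\bar\gamma$ and take real parts. This gives
\eqref{eq:freq} for $|J|\ge L^{40}$, at the cost of a fixed power of $L$. For
$|j|<L^{40}$ we define $h_j$ by \eqref{eq:freq}, at the cost of another such
power. In both cases $q_l$ and $h_j$ are polynomials in $\xi$ without constant
term, whose ordered coefficients of degree $m-1$ have $\mathfrak A$-norm at
most $L^Cm\,\eps^{-(m-1)/10}$. The bounds follow from
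$\|\xi\|_{\ell^1}\le C\eps^{7/4}$.
\end{proof}

\subsection{Size of the resonant terms}
\begin{lemma}[Resonances of low order]\label{lem:dioph}
Outside a set of potentials of probability at most $\eps^{1/200}$, both of the
following hold.
\begin{enumerate}
\item[(a)] $|k\cdot\omega|>\eps^{1/100}$ for every nonzero $k=k'+k''$ with
$|k'|_*\le100\kappa/c_0$, $|k''|_1\le3$ and $\supp k''\subset[-L^9,L^9]$.
\item[(b)] $|k\cdot\varpi(\xi)|>\delta$ for every $\xi\in\Xi$ and every nonzero
$k=k(\jj)$ with $\jj\in\mathcal I_2$ and $\max|j_i|\le\delta^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:count}, part (a) concerns at most $L^C\ee^{C\sqrt\nu L}$
vectors, all supported in $[-L^9,L^9]$. Conditioning on all but one $v_j$ shows
that each fails with probability at most $L^C\eps^{1/100}$. For small $\nu$ the
total is at most $\frac12\eps^{1/200}$.

In part (b), $p_2(k)=-2(j_1-j_3)(j_2-j_3)$ is a nonzero even integer and all
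four indices lie in $\supp k$. If $|k\cdot\omega|\ge1$, the claim follows from
$|\partial_jZ(\xi)|\le C\eps$. The inequality $|k\cdot\omega|<1$ is possible
only if all four indices lie within distance $C$ of $J=j_1$ and some
$\tau_{j_i}\ge1/4$. There are at most $C$ such vectors for each $J$, and each
satisfies $\mathbb P(|k\cdot\omega|<x)\le4x$. Outside probability
$C\eps^{1/2}$ they all obey $|k\cdot\omega|\ge\eps^{1/2}\br J^{-2}$. Since
$\sum k_j=p_1(k)=0$, formula \eqref{eq:freq} gives
$|k\cdot\nabla Z(\xi)|\le C\eps\br J^{-2}$. Hence
$|k\cdot\varpi(\xi)|\ge\frac12\eps^{1/2}\delta^{1/2}>\delta$.
\end{proof}

Let $R^{(4)}$ denote the quartic part of $R$.

\begin{lemma}[The resonant part is quartic in the small modes]\label{lem:size}
Assume Lemma~\ref{lem:dioph}(a), and put
$b_j=\eps^{3/4}\ee^{-s|j|^\theta/4}$. Let a complex point be supported on $d$
modes and satisfy $|u_j|,|\bar u_j|\le5(b_j+x)$, where $0<dx\le\eps$. Then
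\[
 |R^{(4)}|\le C(dx)^4+\delta^{100},\qquad
 |R-R^{(4)}|\le\eps(dx)^4+\delta^{100}.
\]
\end{lemma}

\begin{proof}
We expand
$|u^\jj|\le5^{2m}\sum_\Sigma x^{2m-|\Sigma|}\prod_{i\in\Sigma}b_{j_i}$, where
$\Sigma$ runs over the subsets of $\{1,\dots,2m\}$. Summing over an index
outside $\Sigma$ gives $dx$. Summing over an index in $\Sigma$ gives at most
$C\eps^{3/4}$. The terms with $2m-|\Sigma|\ge4$ therefore contribute at most
$C(dx)^4$ for $m=2$, and for $m\ge3$ at most
\[
 (dx)^4\sum_{m\ge3}C^m\eps^{-(m-1)/20}\eps^{3(2m-4)/4}\le\eps(dx)^4 .
\]

Now let $2m-|\Sigma|\le3$, and let $u^\jj$ occur in $R$. We claim that
\begin{equation}\label{eq:cost}
 \sum_{i\in\Sigma}(L+|j_i|^\theta)>100\kappa/c_0 .
\end{equation}
Suppose not, and write $k(\jj)=k'+k''$, where $k'$ comes from $\Sigma$. Then
$m\le CL$ and $\sum_{i\in\Sigma}|j_i|\le(C\kappa)^{1/\theta}\le L^4$. The
resonance condition gives $|p_2(k(\jj))|\le CL$. Hence $|p_1(k'')|\le L^4$ and
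$|p_2(k'')|\le2L^8$, and Lemma~\ref{lem:three} places $\supp k''$ in
$[-L^9,L^9]$. This contradicts Lemma~\ref{lem:dioph}(a).

Finally, $b_j\le\ee^{-c_0(L+|j|^\theta)}\eps^{1/2}\ee^{-s|j|^\theta/8}$. By
\eqref{eq:cost}, the remaining terms contribute at most
$\delta^{100}\sum_{m\ge2}C^m\eps^{-(m-1)/20}\eps^m\le\delta^{100}$.
\end{proof}

\section{The rank of the resonance module}\label{sec:rank}
For $\xi\in\Xi$, the resonances that matter up to time $T$ form the set
\[
 \mathcal S(\xi)=\{k:\ \supp k\subset[-N,N],\ \ p_1(k)=0,\ \
 |k|_\mu\le6\Phi,\ \ |k\cdot\varpi(\xi)|\le\delta\}.
\]
Since $\mu_j\ge c_0L$ and $|\varpi_j-j^2|\le C$, its elements satisfy
\begin{equation}\label{eq:necessary}
 p_1(k)=0,\qquad|k|_\mu\le6\Phi,\qquad|k|_1\le L^4,\qquad|p_2(k)|\le L^4 .
\end{equation}

\begin{definition}
A vector $k$ is \emph{attached} to a set $A\subset\ZZ$ if its restriction to
the complement of $A$ is $0$, $\pm e_J$ or $\pm(e_J+e_{J'})$, where $J=J'$ is
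allowed.
\end{definition}
The last two cases describe the interactions of order at most two in the modes
outside $A$ that change the total mass of those modes.

\begin{proposition}[Uniform rank bound]\label{prop:rank}
Outside a set of potentials of probability at most $\eps$, the following holds
for every $\xi\in\Xi$. There are a set of modes $A$ with
\[
 \{|j|\le L^{16}\}\subset A\subset\{|j|\le\delta^{-4\nu}\},\qquad|A|\le L^{17},
\]
and a subspace $\Lambda\subset\RR^A$ of dimension less than $n$, such that
every $k\in\mathcal S(\xi)$ attached to $A$ belongs to $\Lambda$. In
particular, every such $k$ is supported in $A$.
\end{proposition}

\begin{proof}
\emph{Chains of resonances.}
Let $A_0=\{|j|\le L^{16}\}$. A \emph{chain} is a sequence of linearly
independent vectors $k^1,k^2,\dots$ satisfying \eqref{eq:necessary}, such that
$k^i$ is attached to $A_{i-1}$, where $A_i=A_{i-1}\cup\supp k^i$. This notion
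depends on neither $\xi$ nor $v$.

Each step adds at most two modes, and they enter $p_2(k^i)$ with the same sign.
By \eqref{eq:necessary}, a new mode $J$ therefore satisfies
$J^2\le L^4\max_{A_{i-1}}j^2+L^4$. For $i\le n$ we obtain
\[
 |A_i|\le L^{17},\qquad\max_{j\in A_i}|j|\le L^{16+3n}\le\delta^{-4\nu}.
\]
Given $\xi$, we extend a chain inside $\mathcal S(\xi)$ for as long as
possible. If it stops at a length $i<n$, then $A=A_i$ and
$\Lambda=\operatorname{span}(k^1,\dots,k^i)$ have the required properties. It
remains to bound the probability that some $\mathcal S(\xi)$ contains a chain
of length $n$.

\emph{The number of chains.}
Fix $k^1,\dots,k^{i-1}$. The modes with $\mu_j<\kappa$ lie in $A_0$. The
restriction of $k^i$ to them has $|\cdot|_*\le6\Phi/c_0$, so
Lemma~\ref{lem:count} leaves $\ee^{C\sqrt\nu\eta}$ possibilities. The
restriction to the rest of $A_{i-1}$ is a sum of at most $6\Phi/\kappa$ signed
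unit vectors. By \eqref{eq:relations} this leaves
$(3L^{17})^{6\Phi/\kappa}\le\ee^{C\nu\eta}$ possibilities.

Once these restrictions and a sign are fixed, the condition $p_1(k^i)=0$
determines $J$, or $J+J'$. In the second case $J^2+J'^2$ takes at most
$2L^4+1$ values. The part outside $A_{i-1}$ thus has at most $CL^4$
possibilities. For small $\nu$ there are at most $\ee^{n\eta/4}$ chains of
length $n$.

\emph{Discretization of the data.}
Given $\xi\in\Xi$, set its coordinates with $|j|>C\eta^{1/\theta}$ to zero and
round the others down to multiples of $\eps\ee^{-2\eta}$. We obtain
$\xi^\circ\in\Xi$ with $\|\xi-\xi^\circ\|_{\ell^1}\le\eps\ee^{-\eta}$. Round
each $q_l(\xi,v)$ in Lemma~\ref{lem:freq} to a multiple $q_l^\circ$ of
$\delta$. The pair $(\xi^\circ,q^\circ)$ belongs to a fixed set of cardinality
at most
\[
 \exp(C\eta^{1+1/\theta}+C\kappa)\le\exp(C\nu n\eta+C\kappa)\le\ee^{n\eta/4}.
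\]

\emph{One chain and one grid point.}
Fix a chain of length $n$ and a pair $(\xi^\circ,q^\circ)$, and write $A=A_n$.
Let $\mathcal E\subset\RR^A$ be the affine subspace of codimension $n$ given by
\[
 \sum_{j\in A}k^i_j\Bigl(j^2+\sum_lq^\circ_lj^{-l}+\tau_jx_j\Bigr)=0
 \qquad(1\le i\le n),
\]
with the convention of \eqref{eq:freq} at $j=0$. It does not depend on $v$. Put
$x(\xi,v)=(v_j+\br j^{-2}h_j(\xi,v))_{j\in A}$.

Suppose that the chain lies in $\mathcal S(\xi)$ for some $\xi$ that rounds to
$(\xi^\circ,q^\circ)$. Then $x(\xi,v)$ satisfies the equations of $\mathcal E$
up to errors at most $L^5\delta$. The matrix $(k^i_j)$ has a nonzero integer
minor of order $n$, whose cofactors are at most $L^{4n}\le\delta^{-4\nu}$. Also
$\tau_j^{-1}\le C\delta^{-4\nu\gamma}$ on $A$. For small $\nu$, Cramer's rule
gives
\[
 \operatorname{dist}_{\ell^\infty}(x(\xi,v),\mathcal E)
 \le CnL^5\delta^{1-4\nu-4\nu\gamma}\le\delta^{1/2}\le\ee^{-\eta}.
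\]
By \eqref{eq:hlip} we conclude that
\begin{equation}\label{eq:tube}
 \operatorname{dist}_{\ell^\infty}(x(\xi^\circ,v),\mathcal E)\le2\ee^{-\eta}.
\end{equation}

To estimate the probability of \eqref{eq:tube}, condition on the $v_j$ with
$j\notin A$. By \eqref{eq:hlip}, the map $(v_j)_{j\in A}\mapsto x(\xi^\circ,v)$
is injective, and its inverse is $(1-\eps)^{-1}$-Lipschitz for the supremum
norm. The inverse therefore multiplies volumes by at most $(1-\eps)^{-|A|}$.
The image lies in the cube $[-1-\eps,1+\eps]^A$. Since $\eps|A|\to0$, the law
of $x(\xi^\circ,v)$ is at most twice the uniform law on this cube.

Choosing a minor of largest modulus in the equations of $\mathcal E$, we
express $n$ coordinates as affine functions of the others, with slopes of
modulus at most one. Given the others, \eqref{eq:tube} confines each of these
$n$ coordinates to an interval of length $4|A|\ee^{-\eta}$. Its probability is
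thus at most $2(2|A|\ee^{-\eta})^n\le\ee^{-3n\eta/4}$.

Summing over chains and grid points gives the total probability
$\ee^{-n\eta/4}\le\eps$.
\end{proof}

\section{Iteration lemma}\label{sec:iteration}
Consider $d$ modes, numbers $\xi_j\ge0$ and $\Delta>0$, and radii with
$\sqrt{\xi_j+\Delta}\le\rho_j\le1$. For $1\le\lambda\le5$ define the complex
domain
\[
 D_\lambda=\{(z,\bar z):\ |z_j|,|\bar z_j|<\lambda\rho_j,\ \
 |z_j\bar z_j-\xi_j|<\lambda\Delta\ \text{ for all }j\},
\]
and let $|F|_\lambda=\sup_{D_\lambda}|F|$. These domains are invariant under
real rotations. A real point with all $|I_j-\xi_j|<\Delta$ lies in $D_1$. A
polydisc of radius $\Delta/100$ around a point of $D_\lambda$ lies in
$D_{\lambda+1/4}$. In our applications $d,\Delta^{-1}\lesssim1$, so Cauchy's
estimate bounds derivatives on a smaller domain by $\lesssim|F|_\lambda$. For
brackets we need a more precise bound, which is proved in Appendix~\ref{app}.

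\begin{lemma}[Poisson brackets]\label{lem:bracket}
For holomorphic $F,G$, $0<h\le1$ and $\lambda+h\le5$,
\[
 |\{F,G\}|_\lambda\le\frac{Cd}{h^2\Delta}\,|F|_{\lambda+h}|G|_{\lambda+h}.
\]
\end{lemma}

Given $\varpi\in\RR^d$ and $\alpha>0$, put
\[
 [F]=\sum_k\chi_\alpha(k\cdot\varpi)F_k,\qquad
 \mathcal GF=\ii\sum_k\psi_\alpha(k\cdot\varpi)F_k .
\]
Both operators preserve reality, and $\{\varpi\cdot I,\mathcal GF\}=[F]-F$. The
functions $\chi_1$ and $\psi_1$ belong to $H^1(\RR)$, so their Fourier
transforms are integrable. Hence $[F]$ and $\alpha\mathcal GF$ are integrals of
$F\circ\mathsf R_{t\varpi/\alpha}$ against fixed integrable functions of $t$.
On every rotation-invariant set we therefore have
\begin{equation}\label{eq:filter}
 \sup|[F]|\le C\sup|F|,\qquad\sup|\mathcal GF|\le C\alpha^{-1}\sup|F|.
\end{equation}

\begin{lemma}[Averaging]\label{lem:avg}
Let $g=g(I)$ and $R$ be real and holomorphic on $D_5$. There is an absolute
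constant $C_*$ with the following property. If
\[
 \vartheta:=C_*\,d\,r^3\,\frac{|g|_5+|R|_5}{\alpha\Delta}\le\frac14,
\]
then there is a real holomorphic canonical map $\Psi$ such that on $D_3$
\[
 (\varpi\cdot I+g+R)\circ\Psi=\varpi\cdot I+g+Q+E,\qquad
 |Q-[R]|_3\le C\vartheta|R|_5,\quad|E|_3\le\ee^{-r}|R|_5,
\]
and $Q_k=0$ unless $|k\cdot\varpi|\le\alpha$. The maps $\Psi^{\pm1}$ are
defined on $D_3$ and change each of the functions $z_j/\rho_j$,
$\bar z_j/\rho_j$, $(I_j-\xi_j)/\Delta$ by at most $\vartheta$. Every rotation
that preserves $R$ also preserves $Q$ and commutes with $\Psi$.
\end{lemma}

\begin{proof}
Put $\lambda_i=5-i/r$ and $R_0=R$. Suppose that after $i$ steps the Hamiltonian
on $D_{\lambda_i}$ is
\[
 \varpi\cdot I+g+Q^{(i)}+R_i,\qquad Q^{(i)}=\sum_{l<i}[R_l],\qquad
 |R_l|_{\lambda_l}\le\vartheta^l|R|_5\quad(l\le i).
\]
Let $\phi_i^t$ be the flow of $G_i=\mathcal GR_i$. The three families of
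functions in the statement are bounded by $5$ on $D_5$. By
Lemma~\ref{lem:bracket} and \eqref{eq:filter}, their brackets with $G_i$ are at
most $\vartheta^{i+1}/(2r)$ on $D_{\lambda_i-1/(2r)}$, provided $C_*$ is large.
For $|t|\le1$ the flow therefore maps $D_{\lambda_{i+1}}$ into that domain, and
changes these functions by at most $\vartheta^{i+1}/(2r)$.

By Taylor's formula, composition with $\phi_i^1$ gives the next Hamiltonian,
with
\[
 R_{i+1}=\int_0^1\bigl\{g+Q^{(i)}+tR_i+(1-t)[R_i],\,G_i\bigr\}
 \circ\phi_i^t\,dt .
\]
The first entry of the bracket is bounded by $|g|_5+C|R|_5$. Another use of
Lemma~\ref{lem:bracket} gives
$|R_{i+1}|_{\lambda_{i+1}}\le\vartheta|R_i|_{\lambda_i}$.

Set $\Psi=\phi_0^1\circ\dots\circ\phi_{r-1}^1$, $Q=Q^{(r)}$ and $E=R_r$. The
displacements add up to at most $\vartheta$. Starting from $D_3$, the backward
flows in the reverse order stay in $D_4$ and define $\Psi^{-1}$. Every step
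preserves invariance under a given rotation.
\end{proof}

\section{Normal forms around the initial actions}\label{sec:second}
Fix a potential outside the exceptional sets of Lemma~\ref{lem:dioph} and
Proposition~\ref{prop:rank}. Fix $\xi\in\Xi$, write $\varpi=\varpi(\xi)$, and
let $A$ and $\Lambda$ be given by that proposition. In this section all modes
satisfy $|j|\le N$. We write $z=z_A+z_{\rm out}$ for the decomposition into the
modes in $A$ and the others.

\subsection{Reduction to the resonance module}
Let $H^\flat$ be the restriction of $H_0+Z+R$ to $|j|\le N$. Up to a constant
it equals $\varpi\cdot I+g+R$. By Proposition~\ref{prop:nf},
\begin{equation}\label{eq:convex}
 \Bigl|g+a_2\sum_jy_j^2\Bigr|\le\eps^{1/2}\|y\|_{\ell^1}^2
 \qquad\text{for }y=I-\xi,\ \ \|y\|_{\ell^1}\le\eps/2 .
\end{equation}
Let $D_\lambda$ be the domains of Section~\ref{sec:iteration} for
\[
 d=2N+1\le\delta^{-1},\qquad\Delta=\delta^{30},\qquad\rho_j=b_j+\delta^{15},
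\]
and take $\alpha=\delta$. Lemma~\ref{lem:size} and \eqref{eq:convex} give
$|g|_5+|R|_5\le C\delta^{56}$, so that $\vartheta\le\delta^{23}$.
Lemma~\ref{lem:avg} yields a map $\Psi_2$ with
\begin{equation}\label{eq:H2}
 H_2:=H^\flat\circ\Psi_2=\varpi\cdot I+g+Q+E_2,\qquad
 |Q-[R]|_3\le C\delta^{79},\quad|Q|_3\le1,\quad|E_2|_3\le\ee^{-r},
\end{equation}
again up to a constant. The maps $\Psi_2^{\pm1}$ change each action by at most
$\delta^{53}$. Since $Q$ is translation invariant,
\begin{equation}\label{eq:dichotomy}
 Q_k\not\equiv0\quad\Longrightarrow\quad
 k\in\mathcal S(\xi)\ \text{ or }\ |k|_\mu>6\Phi .
\end{equation}

Complex rotations give two further estimates. Let $z\in D_1$ be supported in
$|j|\le N_*$. Its translates by complex $a$ with
$|\operatorname{Im}a|\le1/(2N_*)$ lie in $D_2$. By analytic continuation
$\Psi_2^{\pm1}$ commutes with these translations. As its coordinates are
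bounded by one,
\begin{equation}\label{eq:local}
 |\Psi_2^{\pm1}(z)_j|\le\ee^{-|j|/(2N_*)}.
\end{equation}
Next let $z\in D_1$ satisfy $|z_j|,|\bar z_j|\le x_j\rho_j$ with $0<x_j\le1$.
Its rotations with $|\operatorname{Im}\varphi_j|\le\log(1/x_j)$ lie in $D_2$.
Shifting the contour in the integral that defines $Q_k$ gives
\begin{equation}\label{eq:decay}
 |Q_k(z)|\le\prod_jx_j^{|k_j|}.
\end{equation}
We use this together with
\begin{equation}\label{eq:room}
 5\sqrt{\xi_j+\delta^{36}}\le\ee^{-2\mu_j}\rho_j,\qquad
 \sum_k(1+|k|_1)\,\ee^{-|k|_\mu}\le C .
\end{equation}
The first inequality follows from
$\sqrt{\xi_j}\le\eps^{1/8}\ee^{-s|j|^\theta/4}b_j$ and $\mu_j\le\kappa$. The
second follows by summing over each $k_j$ separately, because
$\sum_{|j|\le N}\ee^{-\mu_j}\le2$ and $\mu_j\ge c_0L$.

\begin{lemma}[The inactive mass]\label{lem:out}
Let $z$ be real, with $\|I(z_A)-\xi\|_{\ell^2}\le\delta^{36}$ and
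$\|z_{\rm out}\|_{\ell^2}\le\zeta$. Then $M_{\rm out}=\sum_{j\notin A}I_j$
satisfies $|\{M_{\rm out},H_2\}(z)|\lesssim\zeta^3$.
\end{lemma}

\begin{proof}
The term $E_2$ contributes $\lesssim\ee^{-r}$, and
$\{M_{\rm out},Q\}=\ii\sum_k(\sum_{j\notin A}k_j)Q_k$. We apply
\eqref{eq:decay} with $x_j=\ee^{-2\mu_j}$ on $A$ and
$x_j=\zeta\delta^{-17}\ee^{-2\mu_j}$ outside $A$. By \eqref{eq:room}, the
vectors with $\sum_{j\notin A}|k_j|\ge3$ contribute $\lesssim\zeta^3$.

Any other vector with $\sum_{j\notin A}k_j\ne0$ is attached to $A$ but not
supported in $A$. By Proposition~\ref{prop:rank} it is not in
$\mathcal S(\xi)$. By \eqref{eq:dichotomy}, these vectors contribute at most
$\sum_{|k|_\mu>6\Phi}|k|_1\ee^{-2|k|_\mu}\le C\ee^{-6\Phi}=C\zeta^3$.
\end{proof}

\subsection{Periodic averaging on the active modes}
\begin{lemma}[A definite almost integral]\label{lem:W}
There are $\Delta\in[\delta^{37},\delta^{36}]$ and a real function $W$ of $z_A$
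with the following property. At every real point with
$\|I(z_A)-\xi\|_{\ell^2}\le\Delta$ and $\|z_{\rm out}\|_{\ell^2}\le\zeta$,
\[
 \bigl|W+a_2\|I(z_A)-\xi\|_{\ell^2}^2\bigr|\le C\Delta^2/L,\qquad
 \|\nabla W\|_{\ell^2}\lesssim1,\qquad|\{W,H_2\}|\lesssim\zeta .
\]
\end{lemma}

\begin{proof}
\emph{Dirichlet approximation in the module.}
Restrict $\varpi$ to $A$. Let $\Pi_\Lambda$ be the orthogonal projection onto
$\Lambda$, and put $t_0=L^{-60}\delta^{-36}$. For the integers
$0\le i\le\delta^{-1}$, reduce $it_0\varpi$ modulo $\ZZ^A$ to the unit cube and
apply $\Pi_\Lambda$. The resulting points lie in a ball of radius $L^9$ in
$\Lambda$. An $L^{-61}$-separated subset of this ball has at most
$L^{71n}\le\delta^{-71\nu}$ elements. Hence there are $1\le i\le\delta^{-1}$
and $\mathsf m\in\ZZ^A$ with
$\|\Pi_\Lambda(it_0\varpi-\mathsf m)\|_{\ell^2}\le L^{-61}$. Put
\[
 \Delta=\delta^{36}/i,\qquad
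 \varpi^*=\varpi-(it_0)^{-1}\Pi_\Lambda(it_0\varpi-\mathsf m).
\]
Since $(it_0)^{-1}=L^{60}\Delta$,
\begin{equation}\label{eq:periodic}
 \|\varpi^*-\varpi\|_{\ell^2}\le\Delta/L,\qquad
 k\cdot\varpi^*\in L^{60}\Delta\,\ZZ\quad\text{for all }k\in\Lambda\cap\ZZ^A .
\end{equation}

\emph{The reduced Hamiltonian.}
Let $D'_\lambda$ be the domains on the modes $A$ with this $\Delta$ and the
radii $\sqrt{\xi_j+\Delta}$. Setting $z_{\rm out}=0$, we have
$D'_5\subset D_1$ by \eqref{eq:room}. On $D'_5$ the component $Q_k$ vanishes
unless $\supp k\subset A$, and $|Q_k|\le\ee^{-2|k|_\mu}$. Define
$R'=\sum_{k\in\Lambda}Q_k$ there. Proposition~\ref{prop:rank} and
\eqref{eq:dichotomy} give
\begin{equation}\label{eq:QR}
 |Q-R'|\le C\zeta^3\qquad\text{on }D'_5 .
\end{equation}
By Lemma~\ref{lem:dioph}(b), $[R^{(4)}]$ vanishes on $D'_5$. We estimate the
rest of $[R]$ by \eqref{eq:filter} and Lemma~\ref{lem:size}, with $d=|A|$ and
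$x=\sqrt\Delta$. Together with \eqref{eq:H2} and $\Delta^2\ge\delta^{74}$, this
yields
\begin{equation}\label{eq:Rprime}
 |R'|\le C\bigl(\eps|A|^4\Delta^2+\delta^{79}\bigr)\le\eps^{1/2}\Delta^2
 \qquad\text{on }D'_5 .
\end{equation}
Put $g'=g+(\varpi-\varpi^*)\cdot(I-\xi)$ and $H'=\varpi^*\cdot I+g'+R'$. By
\eqref{eq:convex} and \eqref{eq:periodic}, $|g'|\le C|A|\Delta^2$ on $D'_5$.

\emph{Averaging.}
Apply Lemma~\ref{lem:avg} to $H'$, with the frequency $\varpi^*$ and
$\alpha=L^{60}\Delta/2$. Here $\vartheta\le C|A|^2r^3L^{-60}\le CL^{-11}$. We
obtain
\[
 H'\circ\Psi_3=\varpi^*\cdot I+g'+Q'+E_3,\qquad
 |Q'|\le C\eps^{1/2}\Delta^2,\quad|E_3|\le\ee^{-r}\quad\text{on }D'_3 .
\]
The rotations by $\varphi\in\Lambda^\perp$ preserve $R'$, and hence $Q'$. A
nonzero component $Q'_k$ thus has $k\in\Lambda$ and
$|k\cdot\varpi^*|\le\alpha$. By \eqref{eq:periodic} it has $k\cdot\varpi^*=0$.
Consequently $g'+Q'$ commutes with $\varpi^*\cdot I$, and
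\[
 W=(g'+Q')\circ\Psi_3^{-1}
\]
satisfies $|\{W,H'\}|\lesssim\ee^{-r}$ and $\|\nabla W\|_{\ell^2}\lesssim1$ on
$D'_2$.

The map $\Psi_3^{-1}$ moves the action vector by at most
$|A|^{1/2}\vartheta\Delta\le\Delta/L$ in $\ell^2$. The first assertion now
follows from \eqref{eq:convex}, \eqref{eq:periodic} and the bound on $Q'$.

For the last assertion, only the $A$-components of $X_{H_2}(z)$ matter. The
quadratic part is diagonal, so by Cauchy's estimate they change by
$\lesssim\zeta$ when $z$ is replaced by $z_A$. At $z_A$ they differ from
$X_{H'}(z_A)$ by $\lesssim\zeta^3$, by \eqref{eq:QR} and the bound on $E_2$.
\end{proof}

\section{Stability time}\label{sec:stability}
\subsection{The very high modes}
The mass $M$ commutes with $H\circ\Psi_1$. If $u$ is a small solution of the
Galerkin system, then $w(t)=\ee^{4\ii a_2Mt}\Psi_1^{-1}(u(t))$ is therefore a
solution for the Hamiltonian $H_0+Z+R+E_1$. Put $N'=\delta^{-5\nu}$ and
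$w^\flat=\Pi_{\le N}w$, where $\Pi_{\le N}$ and $\Pi_{>N}$ denote Fourier
projections.

\begin{lemma}[Decoupling]\label{lem:tail}
Whenever $\|w\|_\sigma\le\eps^{3/4}$ and $\|\Pi_{>N'}w\|_\sigma\le\zeta$,
\[
 \|\dot w^\flat-X_{H^\flat}(w^\flat)\|_\sigma\le C\zeta^2,\qquad
 \Bigl|\frac d{dt}\|\Pi_{>N}w\|_\sigma^2\Bigr|\le C\zeta^3 .
\]
\end{lemma}

\begin{proof}
The field of $E_1$ is at most $\ee^{-r}$. Apart from it, only the monomials of
$Z+R$ with an index above $N$ contribute to the left sides. If such a monomial
has at least three factors above $N'$, every term of its vector field has two
inputs above $N'$. By \eqref{eq:field}, the total field of these monomials is
at most $\zeta^2$.

Suppose instead that it has at most two factors above $N'$, and let $k''$ be
their contribution to $k(\jj)$. Since $p_1(k(\jj))=0$ and
$|p_2(k(\jj))|\le Cr$, we have $|p_1(k'')|\le2rN'$ and $|p_2(k'')|\le CrN'^2$.
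By Lemma~\ref{lem:three}, $k''$ is supported below $Cr^2N'^2<N$. The factor
above $N$ must therefore cancel in $k''$, so the two large factors form
$|w_J|^2$. Such monomials commute with every $I_j$, $|j|>N$. Their field on the
modes $|j|\le N$ keeps both large factors as inputs, and again totals at most
$\zeta^2$.
\end{proof}

\subsection{Confinement of the actions}
\begin{proposition}[Stability in normal coordinates]\label{prop:stab}
Let the potential lie outside the exceptional sets of Lemma~\ref{lem:dioph} and
Proposition~\ref{prop:rank}, and let $u(0)$ satisfy \eqref{eq:data}. Then
\[
 \sum_j\br j^{2\sigma}\bigl||w_j(t)|^2-|w_j(0)|^2\bigr|\le\delta
 \qquad(|t|\le T).
\]
\end{proposition}

\begin{proof}
\emph{Initial values.}
By \eqref{eq:nearid}, $\|w(0)\|_G+\|w(0)\|_\sigma\le C\eps$. Since
$10\theta>5$, it follows that $\|\Pi_{>L^{10}}w(0)\|_\sigma\le\ee^{-r}$. Put
$\xi_j=|w_j(0)|^2$ for $|j|\le L^{10}$ and $\xi_j=0$ otherwise. Then
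$\xi\in\Xi$, and we use the objects of Section~\ref{sec:second} for this $\xi$.
Let
\[
 z=\Psi_2^{-1}(w^\flat),\qquad y=I(z_A)-\xi .
\]
We have $w^\flat(0)\in D_1$ and $\|y(0)\|_{\ell^2}\le\delta^{52}$. The point
$z(0)$ is at distance $\lesssim\ee^{-r}$ from
$\Psi_2^{-1}(\Pi_{\le L^{10}}w(0))$. Since $A$ contains all $|j|\le L^{16}$,
estimate \eqref{eq:local} gives $\|z_{\rm out}(0)\|_{\ell^2}\lesssim\ee^{-r}$.

\emph{Continuation.}
Consider the largest interval around zero, inside $[-T,T]$, on which
\begin{equation}\label{eq:boot}
 \|w\|_\sigma\le\eps^{3/4},\quad\|\Pi_{>N'}w\|_\sigma\le\zeta,\quad
 w^\flat\in\overline{D_2},\quad\|z_{\rm out}\|_{\ell^2}\le\zeta,\quad
 \|y\|_{\ell^2}\le\Delta,
\end{equation}
with $\Delta$ from Lemma~\ref{lem:W}. We show that all five conditions hold
strictly on this interval.

The last two imply $z\in D_1$, and hence $w^\flat=\Psi_2(z)\in D_{3/2}$. By
Lemma~\ref{lem:tail} and Cauchy's estimate for $D\Psi_2^{-1}$,
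\[
 \|\dot z-X_{H_2}(z)\|_{\ell^2}\lesssim\zeta^2 .
\]
Lemmas~\ref{lem:out} and~\ref{lem:W} then give
$|\dot M_{\rm out}|\lesssim\zeta^3$ and $|\dot W|\lesssim\zeta$. We integrate
these bounds and the second bound of Lemma~\ref{lem:tail}, using $T\zeta=1/T$:
\begin{equation}\label{eq:improved}
 \|z_{\rm out}\|_{\ell^2}+\|\Pi_{>N}w\|_\sigma\lesssim\zeta T^{-1/2},\qquad
 \|y\|_{\ell^2}^2\le\delta^{104}+C\Delta^2/L+\delta^{-C}/T\le\Delta^2/4 .
\end{equation}
This improves the last two conditions.

Next, $\|w^\flat-\Psi_2(z_A)\|_\sigma\lesssim\|z_{\rm out}\|_{\ell^2}$. By
\eqref{eq:local} with $N_*=\delta^{-4\nu}$, the coordinates of $\Psi_2(z_A)$
above $N'$ are at most $\exp(-\delta^{-\nu}/2)\le\ee^{-r}$. Together with
\eqref{eq:improved}, this gives $\|\Pi_{>N'}w\|_\sigma\le\zeta/2$.

Finally, for $|j|\le N'$ we have $|I_j(w)-I_j(z)|\le\delta^{53}$ and
$|I_j(z)-\xi_j|\le\delta^{36}$. If $5\nu(2\sigma+1)\le1$, we obtain
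\[
 \sum_j\br j^{2\sigma}|I_j(w(t))-I_j(w(0))|
 \le CN'^{\,2\sigma+1}\delta^{36}+2\zeta^2\le\delta .
\]
In particular $\|w\|_\sigma\le C\eps$, which improves the first condition. By
continuity the interval is $[-T,T]$.
\end{proof}

\subsection{Return to the original equation}\label{sub:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the preceding sections with $\sigma+1$ in place of $\sigma$. Let
$\tilde u$ be the Galerkin solution with datum $\Pi_{\le N_\infty}u(0)$. By
Proposition~\ref{prop:stab} and \eqref{eq:nearid}, for $|t|\le T$ we have
$\|\tilde u(t)\|_{\sigma+1}\le C\eps$ and
\[
 \sum_j\br j^{2\sigma}\bigl||\tilde u_j(t)|^2-|\tilde u_j(0)|^2\bigr|
 \le\delta+C\eps^{4-1/20}.
\]
The function $\tilde u$ solves \eqref{eq:NLS} up to an error at most
$1/N_\infty$ in $H^\sigma$, and its initial error has the same bound. The
linear flow is isometric, and the nonlinearity is $1$-Lipschitz on the ball of
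radius $\eps^{1/2}$ in $H^\sigma$. As long as the true solution $u$ stays in
that ball, Gronwall's inequality gives
\[
 \|u(t)-\tilde u(t)\|_\sigma\le2\ee^T/N_\infty\le\eps^{10}\qquad(|t|\le T).
\]
Hence $u$ exists on $[-T,T]$, and the left side of \eqref{eq:conclusion} is at
most $\eps^{7/2}$.

We have proved this for $\eps=\ee^{-L}$ with $L$ a large integer, outside a set
of potentials of probability at most $2\ee^{-L/200}$. Summing over $L$ gives
the statement for almost every potential, and the bound on the law of
$\eps_0$. For a general $\eps$ we use the integer
$\lfloor\log(1/\eps)\rfloor$. This changes $\eps$ and $\Phi_\theta$ by bounded
factors, so \eqref{eq:conclusion} follows.
\end{proof}

\section{Comparison with existing stability theorems}\label{sec:comparison}
The table lists the order of $\log T$ together with the quantity that is
controlled up to time $T$.
\begin{center}\small
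\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}l p{.33\textwidth} p{.27\textwidth} l@{}}
\toprule
Result & Equation and data & Controlled quantity & $\log T$\\
\midrule
\cite{FG13} & NLS; all analytic data & weaker analytic norm, actions
 & $L^{1+\beta}$, $\beta<1$\\
\cite{BMP20} & NLS; all Gevrey data & Gevrey norm & $L^{1+\theta/4}$\\
\cite{BG25} & NLS, dyadic multipliers; all Sobolev data & Sobolev norms
 & $L^2/\log L$\\
\cite{BCGW24} & Schr\"odinger--Poisson; most Gevrey data
 & Gevrey norm, actions & $L^2/\log L$\\
\cite{YL26} & NLS, even potentials; all Gevrey data & Gevrey norm
 & $L^2/\log L$\\
Theorem~\ref{thm:main} & NLS; all analytic data & Sobolev norms, actions
 & $(L^2/\log L)^2$\\
\bottomrule
\end{tabular}
\end{center}

The longer time comes with a loss of regularity. Our argument allows a mass of
order $\delta^{36}$ to reach modes of order $\delta^{-4\nu}$. A fixed Sobolev
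norm does not see such a transfer, but a Gevrey norm would. The independence of
$V_j$ and $V_{-j}$ is also used. Even potentials have exact nontrivial
resonances of degree six, so Lemma~\ref{lem:dioph}(a) fails for them.

\begin{remark}[The exponent four]
We do not prove that $\Phi_1$ is optimal. The following heuristic, analogous to
Basko's for disordered chains \cite{Bas11}, suggests that the power $L^4$
cannot be raised. The strongest resonances should create chaotic motion with
frequencies $\ee^{-cL^2}$. A further monomial can drive Arnold diffusion along
them if its divisor is equally small. The count $\ee^{C\sqrt x}$ suggests that
such divisors first appear among monomials of size $\ee^{-x}$ with
$x\asymp L^4$. Constructing this diffusion remains open, as does the range
$\theta\le1/2$, where our rank bound is too large to give a gain.
\end{remark}

\appendix
\section{Technical lemmas}\label{app}
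\begin{proof}[Proof of Lemma~\ref{lem:count}]
A vector with $|k|_*\le x$ is a sum of at most $x/L$ signed unit vectors with
indices $|j|\le x^{1/\theta}$. This gives the bound
$(4x^{1/\theta}+3)^{x/L}\le\exp(Cx\ell/L)$. For $0<\lambda\le1$ the number of
vectors is also at most
\[
 \ee^{\lambda x}\sum_k\ee^{-\lambda|k|_*}
 \le\ee^{\lambda x}\prod_j\coth\frac{\lambda(1+|j|^\theta)}2
 \le\exp(\lambda x+C\lambda^{-1/\theta}).
\]
The last step compares the sum of the logarithms with
$\int_0^\infty\log\coth(\lambda t^\theta/2)\,dt$. Take
$\lambda=x^{-\theta/(1+\theta)}$. The two special cases follow from the
definitions of $\kappa$ and $\Phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
If all entries of $k$ have the same sign, then $|j|\le j^2\le|p_2|$ on the
support. Otherwise, up to an overall sign, there are two cases.

If $k=e_a-e_b$ with $a\ne b$, then $a-b=p_1\ne0$ and $a+b=p_2/p_1$. Hence
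$|a|,|b|\le(|p_1|+|p_2|)/2$.

If $k=e_a+e_b-e_c$ with $c\ne a,b$, then
\[
 p_1^2-p_2=2(a-c)(b-c)=2(p_1-b)(p_1-a)\ne0 .
\]
The integers $|p_1-a|$ and $|p_1-b|$ are therefore at most $(p_1^2+|p_2|)/2$.
Since $c=p_1-(p_1-a)-(p_1-b)$, all three indices satisfy the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bracket}]
Fix a point of $D_\lambda$ and an index $j$. By symmetry we may assume
$|z_j|\ge|\bar z_j|$. If $|z_j|\le\sqrt\Delta$, moving $z_j$ and $\bar z_j$ by
at most $h\sqrt\Delta/4$ keeps the point in $D_{\lambda+h}$. Cauchy's estimate
then bounds the $j$th term of the bracket by
$C|F|_{\lambda+h}|G|_{\lambda+h}/(h^2\Delta)$.

If $|z_j|>\sqrt\Delta$, replace the pair $(z_j,\bar z_j)$ by
\[
 \bigl(z_j\ee^a,\ (\bar z_j+y/z_j)\ee^{-a}\bigr),\qquad
 |a|\le h/20,\quad|y|\le h\Delta/4 .
\]
The product changes by $y$, and $|y/z_j|\le h\rho_j/4$, so the new point lies
in $D_{\lambda+h}$. At $a=y=0$,
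\[
 \partial_{z_j}F\,\partial_{\bar z_j}G-\partial_{\bar z_j}F\,\partial_{z_j}G
 =\partial_aF\,\partial_yG-\partial_yF\,\partial_aG .
\]
Cauchy's estimate in $(a,y)$ gives the same bound. It remains to sum over the
$d$ indices.
\end{proof}

\end{document}
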